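\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\numberwithin{thm}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title{Fractal dimensions of automatic sets in an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff dimension of every subset of $\R^d$ recognized by a B\"uchi automaton, where the base is any expanding real matrix and the digits are any finitely many vectors. No separation, algebraicity or diagonalizability is assumed. The formula involves only the exact coincidences among values of cycle words modulo periodic subspaces. Its proof also gives the dimension of every homogeneous self-affine measure. We compute the box-counting dimension for all automata on the line and all strongly connected automata in the plane, and we show that it need not exist for a planar automaton with two states.
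\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main Results}

Let $\calA$ be a trim B\"uchi automaton with states $Q$ and accept states $F$. The cycle language $C_q$ of a state $q$ consists of the words on which $\calA$ can run from $q$ to $q$. Block Gorman and Schulz \cite[Theorem B]{BGS22} proved that the set $X\subseteq[0,1]^d$ of points with an accepted base-$k$ expansion has Hausdorff and box-counting dimensions
\begin{equation}\label{source}
d_H(X)=\max_{q\in F}\frac{h(C_q)}{\log k},\qquad d_B(X)=\max_{q\in Q}\frac{h(C_q)}{\log k},
\end{equation}
where $h(C_q)$ is the exponential growth rate of $C_q$. Our purpose is to remove all restrictions on the base and the digits.

Throughout, $M$ is a real $d\times d$ matrix whose eigenvalues have modulus greater than $1$, and the alphabet of $\calA$ is an arbitrary finite set $\Sigma\subseteq\R^d$. The \emph{value} of a finite or infinite word $w$, and the set recognized by $\calA$, are
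\[
\nu(w)=\sum_{i\geq1}M^{-i}w_i,\qquad X=\{\nu(w):\calA\text{ accepts }w\}.
\]
Different words may now have equal or extremely close values, and $M$ may rotate, shear, and expand at several rates. Automata with one state already give all homogeneous self-affine sets, that is, those whose defining maps share a linear part.

Let $\chi_1<\dots<\chi_s$ be the logarithms of the moduli of the eigenvalues of $M$, and let $\R^d=E_1\oplus\dots\oplus E_s$ be the corresponding decomposition into sums of generalized eigenspaces. Put
\[
V_j=E_{j+1}\oplus\dots\oplus E_s,\qquad \ell_j=\frac1{\chi_j}-\frac1{\chi_{j+1}},
\]
with $V_s=0$ and $1/\chi_{s+1}=0$. Call a linear subspace $W$ \emph{periodic} if $M^nW=W$ for some $n\geq1$, and then set $\chi(W)=\frac1n\log|\det(M^n|_W)|$.

A \emph{random word} $P$ of length $|P|=n$ is a random element of $\Sigma^n$. We write $H(P;W)$ for the Shannon entropy of the coset $\nu(P)+W$, and we define
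\[
\psi_j(P)=\min\Big\{\frac{H(P;W)}{|P|}+\chi(W)-\chi(V_j):\ W\supseteq V_j\text{ periodic}\Big\}.
\]
This is the minimum of a finite set of numbers. For an infinite language $L$ let
\[
D(L)=\limsup_{n\to\infty}\max_P\sum_{j=1}^s\ell_j\psi_j(P),\qquad
B(L)=\sum_{j=1}^s\ell_j\limsup_{n\to\infty}\max_P\psi_j(P).
\]
Here $n$ ranges over the lengths of words in $L$, and $P$ over the random words with values in $L\cap\Sigma^n$. For finite $L$ we set $D(L)=0$. The following is our main theorem.

\begin{thmA}
For every expanding matrix $M$, every finite $\Sigma\subseteq\R^d$ and every trim B\"uchi automaton over $\Sigma$:
\begin{enumerate}[(i)]
\item $d_H(X)=\max_{q\in F}D(C_q)$;
\item $d_H(\overline X)=\max_{q\in Q}D(C_q)$.
\end{enumerate}
\end{thmA}

Thus near coincidences between values never lower the Hausdorff dimension. Only exact coincidences modulo periodic subspaces do. For $M=kI$ with the standard digits we have $D(C_q)=h(C_q)/\log k$, as is checked at the end of Section~\ref{cycles}.

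For many bases both halves of \eqref{source} keep their form. Let $h_\nu(L)=\limsup_n\frac1n\log|\nu(L\cap\Sigma^n)|$, with $h_\nu(L)=0$ for finite $L$. Let $\varphi:[0,\infty)\to[0,d]$ be the Kaplan--Yorke function of $M$. It is continuous, vanishes at $0$, has slope $1/\chi_1$ until it reaches $\dim E_1$, has slope $1/\chi_2$ until it reaches $\dim E_1+\dim E_2$, and so on, and is constant after it reaches $d$.

\begin{thmB}
Suppose that no proper periodic subspace contains a nonzero vector $\nu(w)-\nu(w')$ with $w,w'$ finite words of equal length. Then:
\begin{enumerate}[(i)]
\item $d_H(X)=\max_{q\in F}\varphi(h_\nu(C_q))$;
\item $d_B(X)=\max_{q\in Q}\varphi(h_\nu(C_q))$.
\end{enumerate}
\end{thmB}

The hypothesis holds for every digit set if $d=1$, or if $M$ is multiplication on $\mathbb C$ by a number with no real positive-integer power. It holds for all rational digits if $M$ is an integer matrix whose powers $M^n$, $n\geq1$, have irreducible characteristic polynomials, since then every nonzero rational vector is cyclic for each $M^n$.

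The analytic part of the proof of Theorem A is a formula for measures.

\begin{thmC}
Let $\xi_1,\xi_2,\dots$ be independent, identically distributed letters, and let $\mu$ be the law of $\sum_{i\geq1}M^{-i}\xi_i$. For $MW=W$ put $h(W)=\lim_n\frac1nH(\xi_1\cdots\xi_n;W)$. Then
\[
\dim\mu=\sum_{j=1}^s\ell_j\min\{h(W)+\chi(W)-\chi(V_j):\ W\supseteq V_j,\ MW=W\}.
\]
\end{thmC}

One would like an equally general formula for $d_B$. There is none, because $d_B(X)$ need not exist. Banaji \cite{Ba26} has given an example in $\R^3$ which, in our terms, has one state. Theorem B covers the line, and our last result treats the plane.

\begin{thmD}
\leavevmode
\begin{enumerate}[(i)]
\item If $\calA$ is strongly connected, and $d=2$ or $s=1$, then $d_B(X)$ exists and equals $B(C_q)$ for every $q\in F$.
\item For $M=2I$ on $\R^2$ there are digits and a two-state automaton for which $d_B(X)$ does not exist.
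\end{enumerate}
\end{thmD}

Part (i) answers the homogeneous case of \cite[Open Question 1.4]{Ba26}, which asks whether every planar self-affine set has a box-counting dimension.

\subsection{Background}

For integer bases, the link between automata and dimension goes back to the graph-directed constructions of Mauldin and Williams \cite{MW88} and to Merzenich and Staiger \cite{MS94}. Diagonal integer matrices with standard digits lead to the carpets of Bedford and McMullen \cite{Be84,Mc84}. In that setting Kenyon and Peres \cite{KP96a,KP96b} found the Hausdorff dimension of closed invariant sets. The box-counting dimension for reducible graphs is due to Fraser and Jurga \cite{FJ20} in the plane and to Qiu and Wang \cite{QW26} in general. Kirat \cite{Ki26} studies other integer matrices with integer digits by perturbation.

Arbitrary digits bring in the exact overlaps conjecture. After work of Hochman \cite{H14,H15}, Varj\'u \cite{V19} and others, its entropy form on the line was proved in 2026 by OpenAI \cite{O26} and by Kittle and Kogler \cite{KK26}. Rapaport \cite{R26} then treated diagonal systems whose coordinate systems have no exact overlaps. These are the closest predecessors of Theorem C. Li, Pan and Zhang \cite{LPZ26} treat the complementary situation of Zariski dense linear parts. The four papers of 2026 allow the linear part to vary from map to map, which we do not. For a fixed linear part, Theorems A and C allow rotations, Jordan blocks, repeated exponents, and exact overlaps in any quotient.

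For $d=1$, Theorem C is contained in \cite{O26,KK26}, and we claim no priority for the one-dimensional content of Section~\ref{onestate}. The plan of that section is to turn entropy at very fine scales into fluctuations, and to add the fluctuations of disjoint blocks of digits until a subspace is filled. This plan comes from \cite{H14,H15} and from the variance summation method of Kittle and Kogler \cite{KK25}. We produce the subspace as a group of asymptotic translation symmetries, which makes conformality unnecessary. Passing from measures to automata raises a further difficulty: there may be infinitely many periodic subspaces, and the natural estimates are not uniform over them. Section~\ref{cycles} resolves this by a minimax argument and an induction on the dimension of the subspace.

\section{Preliminaries}

\subsection{Bases and periodic subspaces}

All our statements are invariant under linear changes of coordinates. The Euclidean norm $(\sum_{n\geq0}|M^{-n}x|^2)^{1/2}$ is strictly contracted by $M^{-1}$, so we assume from now on that
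\[
\rho:=\|M^{-1}\|<1.
\]
Values of words are uniformly bounded, and $\nu(vw)=\nu(v)+M^{-|v|}\nu(w)$.

We identify $\R^d/W$ with $W^\perp$ and write $\pi_W$ for the orthogonal projection onto $W^\perp$. Say that $W$ is \emph{$n$-periodic} if $M^nW=W$. In that case $\pi_WM^{-n}=\pi_WM^{-n}\pi_W$, so $M^{-n}$ induces a contraction of $\R^d/W$.

\begin{lem}
There is $\kappa\geq1$ such that every periodic subspace is $\kappa$-periodic.
\end{lem}
\begin{proof}
Let $\kappa$ be the least common multiple of the orders of the roots of unity that are ratios of eigenvalues of $M$. For each $n\geq1$, the map $z\mapsto z^n$ is injective and has nonzero derivative on the spectrum of $M^\kappa$. By the holomorphic functional calculus, $M^\kappa$ is a polynomial in $M^{\kappa n}$, and we may take its coefficients real. Hence $M^\kappa$ preserves every $n$-periodic subspace.
\end{proof}

We fix this $\kappa$. The periodic subspaces form a compact space $\calG$ under the metric $\|\pi_W-\pi_{W'}\|$, and both $\dim$ and $\chi$ are continuous on $\calG$.

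\subsection{B\"uchi automata and cycle languages}

A B\"uchi automaton is a finite directed graph with edges labelled by $\Sigma$, together with a nonempty set of start states and a set of accept states. It accepts an infinite word if the word labels a path from a start state that visits accept states infinitely often. It is \emph{trim} if every state lies on such a path. We do not assume determinism.

We write $L^{pre}$ for the set of prefixes of words in $L$, and $L^\omega$ for the set of infinite concatenations of nonempty words in $L$. Let $K_q$ be the compact set of infinite words all of whose prefixes lie in $C_q^{pre}$. It contains $C_q^\omega$. The word $w_{a+1}\cdots w_b$ is denoted by $w(a,b]$. For random words, $PR$, $P^m$ and $P^\omega$ always denote concatenations of independent copies.

\begin{lem}\label{extend}
Suppose $C_q$ is infinite. For each random word $P$ of length $n\geq1$ with values in $C_q^{pre}$, there is a random word $P'$ with values in $C_q$ such that $\kappa$ divides $|P'|$, $n\leq|P'|\leq n+O(1)$, and $\psi_j(P')=\psi_j(P)+O(1/n)$ for all $j$. The constants do not depend on $P$.
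\end{lem}
\begin{proof}
Each word of $C_q^{pre}$ extends to a word of $C_q$ by at most $|Q|$ letters. The lengths of words in $C_q$ are closed under addition, so they include all large multiples of their greatest common divisor. By appending a further cycle word, we can therefore extend all values of $P$ to words of $C_q$ of one length $n+O(1)$ divisible by $\kappa$. The appended word takes boundedly many values, so $H(P';W)=H(P;W)+O(1)$ uniformly in $W$. The claim follows because $H(P;W)\leq n\log|\Sigma|$.
\end{proof}

\subsection{Definition of entropy at unit scale}

We write $H$ for Shannon entropy and $\fl{\cdot}$ for the coordinatewise integer part. For a bounded random vector $Y$ we use the averaged entropy (as in \cite{V19})
\[
H_1(Y)=\int_{[0,1)^d}H(\fl{Y+x})\,dx.
\]
It is translation invariant and equals $H(\fl Y)+O(1)$. If $Y$ takes finitely many values, then $H_1(\pi_WY)$ is continuous in $W$, by dominated convergence.

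Suppose that $|Z(\omega)-Z(\omega')|\leq c(1+|Y(\omega)-Y(\omega')|)$ for all outcomes $\omega,\omega'$. Counting cubes gives
\begin{equation}\label{control}
H(\fl Z\mid\fl Y)=O(\log(2+c)).
\end{equation}
When $c=O(1)$ we say that $Y$ \emph{controls} $Z$. In particular, if $Y$ lies in a subspace, then computing $H_1(Y)$ in orthonormal coordinates of that subspace changes it by $O(1)$.

\subsection{Facts about dimension}

For the definitions and elementary properties of $d_H$ and of the lower and upper box-counting dimensions $d_{\underline B}$ and $d_{\overline B}$, see \cite{F03}. We need two further results.

\begin{fact}[Frostman's lemma; see \cite{F03}]\label{frostman}
A compact set of Hausdorff dimension greater than $\alpha>0$ supports a probability measure that gives mass $O(r^\alpha)$ to every ball of radius $r$.
\end{fact}

\begin{fact}[\cite{Fe23,Y82}]\label{exact}
Let $\mu$ be the stationary measure of finitely many invertible affine contractions chosen with fixed probabilities. Its local dimension exists and equals a constant $\dim\mu$ almost everywhere. Consequently $d_H(\operatorname{supp}\mu)\geq\dim\mu$, and $\dim\mu=\lim_{t\to\infty}H_1(e^tY)/t$ for $Y$ with law $\mu$.
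\end{fact}

\section{Entropy of random words and dimension}

\subsection{Entropy under concatenation}

For a random word $P$ and a subspace $W$, put
\[
u(P;W)=H_1(\pi_WM^{|P|}\nu(P))-c_0,
\]
where $c_0$ is the constant supplied by the next lemma. While $H(P;W)$ distinguishes all values modulo $W$, the quantity $u(P;W)$ distinguishes them only up to the size of a cylinder.

\begin{lem}\label{basic}
For a suitable $c_0$, the following hold with constants depending only on $M$ and $\Sigma$.
\begin{enumerate}[(i)]
\item If $W$ is $|R|$-periodic, then $u(PR;W)\geq u(P;W)+u(R;W)$.
\item If $V\subseteq W$ are $|P|$-periodic, then $u(P;V)\leq H(P;W)+|P|(\chi(W)-\chi(V))+O(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $Y=M^{|P|}\nu(P)$ and $Z=M^{|PR|}\nu(PR)=M^{|R|}(Y+\nu(R))$. Since $M^{-|R|}$ contracts the quotient and $\nu(R)$ is bounded, $\pi_WZ$ controls $\pi_WY$. Therefore
\begin{align*}
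H_1(\pi_WZ)&\geq H(\fl{\pi_WY})+H(\fl{\pi_WZ}\mid Y)-O(1)\\
&\geq H_1(\pi_WY)+H_1(\pi_WM^{|R|}\nu(R))-O(1).
\end{align*}
Take $c_0$ to be the last constant.

(ii) Let $T$ be the map induced by $M^{|P|}$ on $W/V$. Given $\nu(P)+W$, the vector $\pi_VM^{|P|}\nu(P)$ lies in a translate of the image under $T$ of a ball of bounded radius $r$ in $W/V$. As $T^{-1}$ is a contraction, the $1$-neighborhood of this image in $W/V$ lies in the image of the ball of radius $r+1$. By comparing volumes, the translate meets $O(|\det T|)$ unit cubes. Finally, $\log|\det T|=|P|(\chi(W)-\chi(V))$.
\end{proof}

If $W$ is $|P|$-periodic, then $u(P^m;W)$ is superadditive in $m$ and $H(P^m;W)$ is subadditive. We may thus define the rates
\[
p(P;W)=\lim_{m\to\infty}\frac{u(P^m;W)}{m|P|},\qquad h(P;W)=\lim_{m\to\infty}\frac{H(P^m;W)}{m|P|}.
\]
Both are nonnegative. The first limit is also a supremum, and the second an infimum.

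For a fixed subspace, little exact entropy is lost under concatenation. The proof counts lattice points by means of algebraic conjugates, in the manner of Garsia \cite{G62}.

\begin{lem}\label{carry}
For each $W\in\calG$ there is $c_W$ such that, whenever $|P|$ and $|R|$ are positive multiples of $\kappa$,
\[
H(PR;W)\geq H(P;W)+H(R;W)-c_W\log(1+|P|).
\]
\end{lem}
\begin{proof}
Let $n=|P|$ and work in $\R^d/W$. The left side is the entropy of the sum of the independent vectors $M^n\nu(P)$ and $\nu(R)$, whose entropies are $H(P;W)$ and $H(R;W)$. It suffices to show that each value of the sum has $(1+n)^{O(1)}$ decompositions.

Make $\R^d/W$ a module over $\Lambda=\Q[x,x^{-1}]$ by letting $x$ act as $M^\kappa$. Let $\Delta$ be the finite set of classes of the vectors $M^\kappa(\nu(v)-\nu(v'))$ with $v,v'\in\Sigma^\kappa$. The first summands of two decompositions differ by an element of the form
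\[
z=\sum_{0\leq i<n/\kappa}x^i\delta_i=\sum_{i<0}x^i\delta_i,\qquad\delta_i\in\Delta,
\]
where both sums are finite. We count these elements.

Since $\Lambda$ is a principal ideal domain, the module generated by $\Delta$ is a finite direct sum of modules $\Lambda/(g)$. Here either $g=0$, or $g\in\Z[x]$ is primitive with $g(0)\neq0$. It is enough to count the images of $z$ in one summand. After multiplication by a fixed integer, such an image has two representatives $a,b\in\Z[x,x^{-1}]$ with bounded coefficients. For a constant $c\geq0$, the exponents of $a$ lie in $[-c,n+c]$ and those of $b$ are at most $c$. If $g=0$, then $a=b$, which leaves $O(1)$ possibilities.

Otherwise Gauss's lemma gives $a-b=gf$ with $f\in\Z[x,x^{-1}]$. Write $f=f_++f_-$, separating the nonnegative from the negative exponents. Then $a-gf_+=b+gf_-$ is an integer representative with exponents in $[-c,c+\deg g]$. So the image lies in a fixed finitely generated subgroup of the finite-dimensional $\Q$-space $\Lambda/(g)$, and hence in a fixed lattice.

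On the complexification of this space, linear coordinates are given by the derivatives at the roots $\alpha$ of $g$, of orders less than the multiplicity of $\alpha$. For $|\alpha|\leq1$ these coordinates are at most $(1+n)^{O(1)}$ in modulus, as we see from $a$. For $|\alpha|>1$ they are bounded, as we see from $b$. The lattice has $(1+n)^{O(1)}$ points satisfying these bounds.
\end{proof}

\subsection{Entropy at Euclidean scales}

The next lemma is the entropy form of McMullen's approximate squares. Its corollary is a Ledrappier--Young formula of the kind proved in \cite{KP96a,FH09,Fe23}.

\begin{lem}\label{scales}
Let $w$ be a random infinite word and $t\geq2$. Let $n_1\geq\dots\geq n_{s+1}=0$ be integers with $n_j=t/\chi_j+O(1)$, and put $Z_j=\fl{\pi_{V_j}M^{n_j}\nu(w(0,n_j])}$. Then, uniformly in the law of $w$:
\begin{enumerate}[(i)]
\item $H_1(e^t\nu(w))=H(Z_1,\dots,Z_s)+O(\log t)$;
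\item $H(Z_1,\dots,Z_s)\leq\sum_j\big(u(w(0,n_j];V_j)-u(w(0,n_{j+1}];V_j)\big)+O(1)$;
\item $H(Z_1,\dots,Z_s)\geq\sum_ju(w(n_{j+1},n_j];V_j)-O(1)$ if the words $w(n_{j+1},n_j]$ are independent.
\end{enumerate}
\end{lem}
\begin{proof}
The singular values of $M^n|_{E_i}$ equal $e^{n\chi_i}$ up to factors polynomial in $n$. For $i\leq j$ we have $n_j\chi_i\leq t+O(1)$, with equality up to $O(1)$ when $i=j$. Hence the norms $\max_j|\pi_{V_j}M^{n_j}x|$ and $e^t|x|$ agree up to a factor $t^{O(1)}$. Since $M^{n_j}(\nu(w)-\nu(w(0,n_j]))$ is bounded, (i) follows from \eqref{control}.

By the chain rule, $H(Z_1,\dots,Z_s)=\sum_jH(Z_j\mid Z_{j+1},\dots,Z_s)$. The vector
\[
Z_j'=\fl{\pi_{V_j}M^{n_{j+1}}\nu(w(0,n_{j+1}])}
\]
is controlled by $Z_j$. It is also controlled by $Z_{j+1}$ if $j<s$, and it is zero if $j=s$. So the $j$th term is at most $H(Z_j\mid Z_j')+O(1)=H(Z_j)-H(Z_j')+O(1)$, which gives (ii). The same term is at least $H(Z_j\mid w(0,n_{j+1}])$, which gives (iii).
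\end{proof}

\begin{cor}\label{LY}
For every nonempty random word $P$, the law of $\nu(P^\omega)$ has dimension $\sum_j\ell_j\,p(P;V_j)$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{scales} with each $n_j$ divisible by $|P|$, and use Fact~\ref{exact}.
\end{proof}

\section{The case of independent digits}\label{onestate}

In this section we express the rate $p$ in terms of the rate $h$.

\subsection{Entropy below the unit scale}

Let $\eta$ be the binary entropy function. We begin with an estimate at a single scale.

\begin{lem}\label{onescale}
Let $Y,T,U$ be independent, where $Y$ and $T$ take finitely many values in $\R^d$ and $U$ is uniform on $[0,1)^d$. Then, for a constant $c$ depending only on $d$,
\[
H(\fl{Y+U}\mid U,\,Y+T)\leq c\,(\Ex|Y-\Ex Y|+\Ex|T-\Ex T|).
\]
\end{lem}
\begin{proof}
Let $\zeta$ be a bounded real random variable and $\sigma^2=\Ex\zeta^2$. The integer $\fl{\zeta+x}$ is determined by the events $\zeta+x\geq m$ for $m\in\Z$. Subadditivity of entropy and Chebyshev's inequality give
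\[
H_1(\zeta)\leq\int_\R\eta(\Pr(\zeta\geq x))\,dx\leq\int_\R\eta\big(\min\{\tfrac12,\sigma^2/x^2\}\big)\,dx=O(\sigma).
\]
Summing over coordinates, $H_1(Y)=O((\Ex|Y|^2)^{1/2})$ for every bounded random vector.

By translation invariance we may assume $\Ex Y=\Ex T=0$. Put $S=Y+T$ and $a=\Ex|Y|+\Ex|T|$; we may assume $a>0$. Apply the preceding bound conditionally on $S$, and then the Cauchy--Schwarz inequality. The entropy in the statement is at most a constant times
\[
\Ex\big[\Ex(|Y|^2\mid S)^{1/2}\big]\leq\big(\Ex(a+|S|)\big)^{1/2}\Big(\Ex\frac{|Y|^2}{a+|S|}\Big)^{1/2}.
\]
We have $\Ex(a+|S|)\leq2a$. Since $|Y|\leq|S|+|T|$, we also have
\[
\frac{|Y|^2}{a+|S|}\leq|Y|+\frac{|Y|\,|T|}{a}.
\]
By independence, the right side has expectation at most $2a$.
\end{proof}

Let $\Omega=\{x:|x|\leq\sqrt d<|Mx|\}$. Its closure is compact and omits $0$. For every $x\neq0$ there is exactly one $l\in\Z$ with $M^lx\in\Omega$, and $l\geq0$ if $|x|\leq\sqrt d$. For a finitely valued random vector $Y$ define
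\[
\beta(Y)=\max\Pr(Y'-Y''\in\Omega),
\]
where the maximum is over all couplings in which both $Y'$ and $Y''$ have the law of $Y$. Note that $\beta(M^jY)=0$ for all large $j$.

The constant in the next lemma does not depend on how close the values of $Y$ are to one another. This is why no separation hypothesis is needed.

\begin{lem}\label{allscales}
Let $S$ be the sum of $k$ independent copies of a finitely valued random vector $Y$. Then, for a constant $c_1$ depending only on $M$,
\[
k\big(H(Y)-H_1(Y)\big)-H(S)\leq c_1k^2\sum_{j\geq0}\beta(M^jY).
\]
\end{lem}
\begin{proof}
Let $\mathbf Y=(Y^1,\dots,Y^k)$ be the copies. Let $U_0,U_1,\dots$ be uniform on $[0,1)^d$, independent of each other and of $\mathbf Y$. Let $\calF_j$ be generated by the $U_l$ and the $\fl{M^lY^i+U_l}$ with $l\leq j$ and $i\leq k$. Then $H(\mathbf Y\mid\calF_0)=k(H(Y)-H_1(Y))$, and $\mathbf Y$ is $\calF_j$-measurable for large $j$. By the chain rule, the left side of the claimed inequality is at most
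\begin{equation}\label{telescope}
H(\mathbf Y\mid\calF_0,S)\leq\sum_{j\geq0}\sum_{i=1}^kH(\fl{M^{j+1}Y^i+U_{j+1}}\mid\calF_j,S,U_{j+1}).
\end{equation}

Fix $j$. Given $\calF_j$, the vectors $Y^1,\dots,Y^k,U_{j+1}$ are independent. Apply Lemma~\ref{onescale} conditionally to $M^{j+1}Y^i$ and $M^{j+1}(S-Y^i)$. By the triangle inequality and symmetry, each term with index $j$ in \eqref{telescope} is at most
\[
ck\|M\|\;\Ex\big|M^j(Y^1-\Ex(Y^1\mid\calF_j))\big|\leq ck\|M\|\;\Ex|M^j(Y^1-Y')|,
\]
where $Y'$ is a conditionally independent copy of $Y^1$ given $\calF_j$.

The vector $Y'$ has the law of $Y$, and $M^jY^1$ and $M^jY'$ lie in a common unit cube. So if $Y^1\neq Y'$, then $M^{j+l}(Y^1-Y')\in\Omega$ for some $l\geq0$, and in that case $|M^j(Y^1-Y')|\leq\rho^l\sqrt d$. Thus
\[
\Ex|M^j(Y^1-Y')|\leq\sqrt d\sum_{l\geq0}\rho^l\beta(M^{j+l}Y).
\]
Summing over $i$ and $j$ proves the lemma.
\end{proof}

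\subsection{Asymptotic translation symmetries}

In this subsection $\xi_0,\xi_1,\dots$ are independent copies of a random letter $\xi$. We abbreviate $p(W)=p(\xi;W)$ and $h(W)=h(\xi;W)$. For a finite interval $I\subseteq\N$ let $Y_I=\sum_{i\in I}M^i\xi_i$, and let $\lambda_I$ be its law. The vector $Y_n:=Y_{[0,n)}$ has the law of $M^n\nu(\xi^n)$. Writing $\tau_vf=f(\cdot-v)$, define
\[
G=\Big\{v\in\R^d:\ \lim_{N\to\infty}\|\lambda_{[a,N)}*(f-\tau_vf)\|_{1}=0\text{ for all }a\in\N\text{ and }f\in L^1(\R^d)\Big\}.
\]

\begin{lem}\label{subspace}
$G$ is a linear subspace, and $MG=G$.
\end{lem}
\begin{proof}
The set $G$ is a subgroup, and it is closed because translation is continuous in $L^1$. Convolution with a probability measure contracts $L^1$, so the defining condition for $a+1$ implies the condition for $a$. Since $M$ carries $\lambda_{[a,N)}$ to $\lambda_{[a+1,N+1)}$, it follows that $MG=G$.

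The identity component $G^\circ$ of a closed subgroup of $\R^d$ is a subspace that is open in the subgroup, and here $MG^\circ=G^\circ$. If $v\in G$, then $M^{-n}v\to0$. Hence $M^{-n}v\in G^\circ$ for large $n$, and so $v\in G^\circ$.
\end{proof}

The second half of the next proof uses the coupling idea of Mineka \cite{Mi73}.

\begin{lem}\label{nonzero}
If $p(0)<h(0)$, then $G\neq0$.
\end{lem}
\begin{proof}
A sum of $k$ letters takes at most $(k+1)^{|\Sigma|}$ values. So the sum of $k$ independent copies of $Y_n$ has entropy at most $n|\Sigma|\log(k+1)$. Fix $k$ with
\[
k(h(0)-p(0))-|\Sigma|\log(k+1)\geq2.
\]
For fixed $a\in\N$ we have $H(M^aY_n)\geq nh(0)$ and $H_1(M^aY_n)=np(0)+o(n)$. For large $n$, Lemma~\ref{allscales} applied to $M^aY_n$ therefore gives
\[
\sum_{j\geq a}\beta(M^jY_n)\geq\frac{n}{c_1k^2}.
\]
Only finitely many terms are nonzero, and some residue class of $j$ modulo $n$ contributes at least $1/(c_1k^2)$. The vector $M^jY_n$ has the law of $Y_{[j,j+n)}$, and the intervals $[j,j+n)$ in one residue class are disjoint. Repeat the argument with $a$ beyond all intervals already chosen. This produces disjoint finite intervals $I_1,I_2,\dots$ with $\sum_m\beta(Y_{I_m})=\infty$.

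Choose couplings $(Y_m',Y_m'')$ attaining $\beta(Y_{I_m})$, independently for different $m$. By compactness there is $v\in\overline\Omega$ such that
\[
\sum_m\Pr(|Y_m'-Y_m''-v|<\delta)=\infty\quad\text{for every }\delta>0.
\]
As $v\neq0$, it remains to show that $v\in G$.

Fix $a\in\N$, $f\in L^1$, an integer $r\geq1$ and $\delta>0$. Realize each $Y_{I_m}$ by choosing between $Y_m'$ and $Y_m''$ with an independent fair coin. Call $m$ \emph{good} if $I_m\subseteq[a,\infty)$ and $|Y_m'-Y_m''-v|<\delta$. By the Borel--Cantelli lemma, the probability that $[a,N)$ contains $r$ good intervals tends to $1$ as $N\to\infty$.

On that event, condition on everything except the coins of the first $r$ good intervals in $[a,N)$. Then $Y_{[a,N)}$ is a constant plus $\sum_{l=1}^r\epsilon_lv_l$, where the $\epsilon_l$ are independent fair bits and $|v_l-v|<\delta$. This sum is within $r\delta$ of $(\sum_l\epsilon_l)v$. The binomial law differs from its shift by one by $O(r^{-1/2})$ in total variation. Hence
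\[
\limsup_{N\to\infty}\|\lambda_{[a,N)}*(f-\tau_vf)\|_1\leq O(r^{-1/2})\|f\|_1+2\sup_{|z|\leq r\delta}\|f-\tau_zf\|_1.
\]
Let $\delta\to0$ and then $r\to\infty$.
\end{proof}

\begin{lem}\label{filled}
$p(0)\geq p(G)+\chi(G)$.
\end{lem}
\begin{proof}
Fix $m\geq1$. Let $U$ be uniform on $[0,1)^d$ and $T$ uniform on the unit ball of $G$, independent of each other and of the digits. For $N\geq m$ put
\[
Z=Y_N+U,\qquad Z'=Z+M^mT.
\]
Apply the definition of $G$ to the density of $U$. By dominated convergence, $Z$ and $Z'$ can be coupled so that they differ with probability $\varepsilon_N\to0$.

Write $J(Z)=H(\fl Z\mid\fl{M^{-m}Z})$. Conditioning also on whether $Z=Z'$ changes each of $J(Z)$ and $J(Z')$ by at most $\eta(\varepsilon_N)$. On the event $Z=Z'$ the two conditional entropies agree, and on its complement both are bounded in terms of $m$. Thus $J(Z)-J(Z')\to0$ as $N\to\infty$.

In the rest of the proof the implied constants are independent of $m$ and $N$. The vector $M^{-m}Z$ is controlled by $Z$. It lies within bounded distance of $M^{-m}Y_{[m,N)}$, which has the law of $Y_{N-m}$. So
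\[
J(Z)=H_1(Y_N)-H_1(Y_{N-m})+O(1).
\]
Given $Y_{[m,N)}$ and $U$, the vector $\fl{M^{-m}Z'}$ takes boundedly many values. Also $Y_m+M^mT$ controls $\pi_GY_m$. These two observations give, in turn,
\[
J(Z')\geq H_1(Y_m+M^mT)-O(1)\geq H_1(\pi_GY_m)+H(\fl{Y_m+M^mT}\mid Y_m)-O(1).
\]
The law of $M^mT$ gives mass $O(e^{-m\chi(G)})$ to each unit cube, so the last entropy is at least $m\chi(G)-O(1)$. Altogether,
\[
mp(0)\geq\liminf_{N\to\infty}\big(H_1(Y_N)-H_1(Y_{N-m})\big)\geq H_1(\pi_GY_m)+m\chi(G)-O(1).
\]
Divide by $m$ and let $m\to\infty$.
\end{proof}

\begin{thm}\label{formula}
Let $P$ be a random word of length $n\geq1$, and let $V$ be $n$-periodic. Then
\[
p(P;V)+\chi(V)=\min\{h(P;W)+\chi(W):\ W\supseteq V\text{ is $n$-periodic}\}.
\]
\end{thm}
\begin{proof}
By Lemma~\ref{basic}(ii), the left side is at most each number on the right. We must find one $W$ that gives the reverse inequality. Replacing $M$ by $M^n$, and $P$ by the single letter $M^n\nu(P)$, multiplies $p$, $h$ and $\chi$ by $n$. So assume $n=1$.

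We use induction on the codimension of $V$. If $p(V)=h(V)$, as happens when $V=\R^d$, take $W=V$. Otherwise $p(V)<h(V)$, and we apply Lemmas~\ref{subspace}--\ref{filled} to the base and digits induced on $\R^d/V$. The preimage $V'\supsetneq V$ of the resulting subspace $G$ is invariant, and
\[
p(V)+\chi(V)\geq p(V')+\chi(V').
\]
The inductive hypothesis for $V'$ supplies $W$.
\end{proof}

Theorem C follows from Corollary~\ref{LY} and the case $n=1$, $V=V_j$ of Theorem~\ref{formula}.

\section{Cycle languages and Hausdorff dimension}\label{cycles}

The definition of $D$ involves $H(P;W)$, whereas Theorem~\ref{formula} involves the rate $h(P;W)$. Lemma~\ref{carry} compares the two, but with a constant that depends on $W$. To handle all subspaces at once we concatenate several random words, in proportions given by the minimax theorem.

\begin{fact}[\cite{S58}]\label{sion}
Let $A$ and $A'$ be convex subsets of topological vector spaces, with $A$ compact. Let $\Phi:A\times A'\to\R$ be affine and lower semicontinuous in the first variable, and affine and continuous in the second. Then $\min_{A}\sup_{A'}\Phi=\sup_{A'}\min_A\Phi$.
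\end{fact}

\begin{lem}\label{uniform}
Let $P_1,P_2,\dots$ be random words with values in $C_q$, whose lengths are multiples of $\kappa$ tending to infinity. Suppose that $\psi_j(P_i)\geq a_j$ for all $i$ and $j$. Then for every $\varepsilon>0$ there is a random word $R$ with values in $C_q$ such that $p(R;V_j)>a_j-\varepsilon$ for all $j$.
\end{lem}
\begin{proof}
For $W\in\calG$ put
\[
\gamma(W)=\max\{a_j+\chi(V_j):V_j\subseteq W\}.
\]
This function is real valued because $V_s=0$. It is upper semicontinuous and nondecreasing under inclusion. By hypothesis, $H(P_i;W)/|P_i|+\chi(W)\geq\gamma(W)$ for all $i$ and $W$.

Let $\calP_n$ be the family of nonempty finite concatenations of those $P_i$ that have length at least $n$. For $R\in\calP_n$ define three functions on $\calG$:
\[
f_R=h(R;\cdot)+\chi,\qquad g_R=p(R;\cdot)+\chi,\qquad\phi_R=\frac{u(R;\cdot)}{|R|}+\chi.
\]
Each $\phi_R$ is continuous, and $\phi_{R^{m!}}$ increases to $g_R$ as $m\to\infty$ by Lemma~\ref{basic}(i). By Theorem~\ref{formula},
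\begin{equation}\label{envelope}
g_R(W)=\min\{f_R(W'):W\subseteq W'\in\calG\}.
\end{equation}
Apply Lemma~\ref{carry} to $R^m$, removing one factor $P_i$ at a time from the left, and let $m\to\infty$. This gives
\begin{equation}\label{pointwise}
f_R(W)\geq\gamma(W)-c_W\frac{\log(1+n)}n\qquad(R\in\calP_n).
\end{equation}

Let $\calG_r$ be the compact set of periodic subspaces of dimension at least $r$. We prove the following statement by downward induction on $r$:
\begin{center}
for all $n$ and $\varepsilon>0$ there is $R\in\calP_n$ with $g_R>\gamma-\varepsilon$ on $\calG_r$.
\end{center}
The case $r=d+1$ is vacuous, and the case $r=0$ implies the lemma.

Assume the statement for $r+1$, and fix $n$ and $\varepsilon$. For $l\geq n$ choose $R_l\in\calP_l\subseteq\calP_n$ with $g_{R_l}>\gamma-1/l$ on $\calG_{r+1}$. Let $W\in\calG_r$. Every periodic $W'\supsetneq W$ lies in $\calG_{r+1}$, so
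\[
f_{R_l}(W')\geq g_{R_l}(W')>\gamma(W')-1/l\geq\gamma(W)-1/l.
\]
By \eqref{envelope}, $g_{R_l}(W)\geq\min\{f_{R_l}(W),\gamma(W)-1/l\}$. Then \eqref{pointwise} shows that $\liminf_lg_{R_l}(W)\geq\gamma(W)$.

For every Borel probability measure $\sigma$ on $\calG_r$, monotone convergence and Fatou's lemma now give
\[
\sup_{R\in\calP_n}\int\phi_R\,d\sigma\geq\liminf_{l\to\infty}\int g_{R_l}\,d\sigma\geq\int\gamma\,d\sigma.
\]
Apply Fact~\ref{sion} to $\Phi(\sigma,\phi)=\int(\phi-\gamma)\,d\sigma$. Here $\sigma$ ranges over the probability measures on $\calG_r$ with the weak topology, and $\phi$ ranges over the convex hull of $\{\phi_R:R\in\calP_n\}$ with the uniform norm. We obtain $T_1,\dots,T_b\in\calP_n$ and positive weights $\theta_i$ summing to $1$ such that
\[
\sum_i\theta_i\phi_{T_i}>\gamma-\varepsilon/2\quad\text{on }\calG_r.
\]
At the cost of replacing $\varepsilon/2$ by $\varepsilon$, we may take the weights rational. Choose positive integers $m_i$ with $m_i|T_i|$ proportional to $\theta_i$, and let $R=T_1^{m_1}\cdots T_b^{m_b}\in\calP_n$. By Lemma~\ref{basic}(i), $g_R\geq\phi_R\geq\sum_i\theta_i\phi_{T_i}$. This completes the induction.
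\end{proof}

The upper bound in the next theorem uses a logarithmic average over scales. It plays the role of the selection of scales in \cite{Mc84,KP96a}.

\begin{thm}\label{cycle}
If $C_q$ is infinite, then $d_H(\nu(C_q^\omega))=d_H(\nu(K_q))=D(C_q)$.
\end{thm}
\begin{proof}
We first show that $d_H(\nu(C_q^\omega))\geq D(C_q)$. By Lemma~\ref{extend}, the limit superior defining $D(C_q)$ is attained along random words $P_i$ whose lengths are multiples of $\kappa$. After passing to a subsequence, $\psi_j(P_i)$ tends to some $a_j$ for each $j$, and $\sum_j\ell_ja_j=D(C_q)$. Lemma~\ref{uniform}, applied to a tail of the sequence, gives a random word $R$ with values in $C_q$ and $p(R;V_j)>a_j-2\varepsilon$ for all $j$. The law of $\nu(R^\omega)$ is supported on a compact subset of $\nu(C_q^\omega)$. The bound follows from Corollary~\ref{LY} and Fact~\ref{exact} on letting $\varepsilon\to0$.

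It remains to show that $d_H(\nu(K_q))\leq D(C_q)$. Suppose $0<\alpha<d_H(\nu(K_q))$. Lift the measure of Fact~\ref{frostman} through the continuous surjection of compact spaces $K_q\to\nu(K_q)$. This gives a random $w\in K_q$ with $H_1(e^t\nu(w))\geq\alpha t-O(1)$.

For real $t\geq0$ put $u_j(t)=u(w(0,\kappa\fl{t/\kappa}];V_j)$, so that $|u_j(t)|=O(1+t)$. By Lemma~\ref{scales},
\[
\alpha t\leq\sum_j\big(u_j(t/\chi_j)-u_j(t/\chi_{j+1})\big)+O(\log t)\qquad(t\geq2).
\]
For each fixed $c\geq0$, a change of variables gives
\[
\int_2^Tu_j(ct)\frac{dt}{t^2}=c\int_2^Tu_j(t)\frac{dt}{t^2}+O(1).
\]
Dividing the previous inequality by $t^2$ and integrating, we get
\[
\alpha\log T\leq\int_2^T\sum_j\ell_ju_j(t)\frac{dt}{t^2}+O(1).
\]
On the other hand, Lemmas~\ref{basic}(ii) and~\ref{extend} give $\sum_j\ell_ju_j(t)\leq t(D(C_q)+o(1))$. Letting $T\to\infty$ yields $\alpha\leq D(C_q)$.
\end{proof}

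\begin{proof}[Proof of Theorem A]
We decompose accepting runs as in \cite{BGS22}. The accepted language is the union of the sets $vC_q^\omega$, where $q\in F$ lies on a cycle and $v$ leads from a start state to $q$. By trimness, there is at least one such $q$, and each has at least one such $v$. The set $\nu(vC_q^\omega)$ is an invertible affine image of $\nu(C_q^\omega)$. So (i) follows from Theorem~\ref{cycle} and the countable stability of $d_H$.

By trimness and K\H{o}nig's lemma, making every state accepting replaces the accepted language by its closure. Since $\nu$ is continuous on the compact space $\Sigma^\omega$, it replaces $X$ by $\overline X$. The cycle languages are unchanged, so (ii) follows from (i).
\end{proof}

To recover the Hausdorff formula in \eqref{source}, let $M=kI$ and $\Sigma=\{0,\dots,k-1\}^d$. Then $w\mapsto M^n\nu(w)$ maps $\Sigma^n$ injectively into $\Z^d$, so $u(P;0)+c_0=H(P;0)=H(P)$. Lemma~\ref{basic}(ii) gives $\psi_1(P)=(H(P)+O(1))/|P|$. Maximizing over $P$ gives $D(C_q)=h(C_q)/\log k$.

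\section{Box-counting dimension}

\subsection{When both formulas keep their form}

Comparing slopes shows that, for $x\geq0$,
\begin{equation}\label{KY}
\varphi(x)=\sum_j\ell_j\min\{x,\chi(\R^d)-\chi(V_j)\}
=\min\Big\{d,\ \min_j\Big(\frac x{\chi_j}+\sum_{i<j}\Big(1-\frac{\chi_i}{\chi_j}\Big)\dim E_i\Big)\Big\}.
\end{equation}

\begin{proof}[Proof of Theorem B]
By hypothesis $H(P;W)=H(P;0)$ for every proper periodic $W$. Hence
\[
\psi_j(P)=\min\{H(P;0)/|P|,\ \chi(\R^d)-\chi(V_j)\}.
\]
All these quantities are maximized when $\nu(P)$ is uniform on $\nu(C_q\cap\Sigma^n)$. Thus $D(C_q)=\varphi(h_\nu(C_q))$ by \eqref{KY}. Theorem A gives (i). With $x=\max_{q\in Q}h_\nu(C_q)$, it also gives
\[
d_{\underline B}(X)=d_{\underline B}(\overline X)\geq d_H(\overline X)=\varphi(x).
\]

For the upper bound, cut a finite run at its last visit to its initial state, remove the next edge, and repeat. This splits its label into at most $|Q|$ cycle words separated by single letters. For runs of length $n$ there are polynomially many choices of the states, the letters and their positions. So the prefixes of length $n$ of accepted words have at most $e^{nx+o(n)}$ values, and $X$ is covered by that many translates of the image of a fixed ball under $M^{-n}$.

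Take $n=\lceil t/\chi_j\rceil$. Each translate is covered by $\exp(\sum_{i<j}(t-n\chi_i)\dim E_i+o(t))$ balls of radius $e^{-t}$. As $j$ is arbitrary, \eqref{KY} gives $d_{\overline B}(X)\leq\varphi(x)$.
\end{proof}

\subsection{Strongly connected automata in the plane}

\begin{proof}[Proof of Theorem D(i)]
Let $q\in F$, and let $b_j=\limsup_n\max_P\psi_j(P)$ be as in the definition of $B(C_q)$. The set $X$ contains an affine copy of $\nu(C_q^\omega)$. Every start state can be reached from $q$, so $X$ is also covered by finitely many affine copies of $\nu(K_q)$.

By Lemmas~\ref{extend} and~\ref{uniform}, for each $j$ there is a random word $R_j$ with values in $C_q$ and $p(R_j;V_j)>b_j-\varepsilon$. After taking powers, these words have a common length. Given $t$, choose the $n_j$ of Lemma~\ref{scales} divisible by this length. Form $w\in C_q^\omega$ by filling the positions in $(n_{j+1},n_j]$ with independent copies of $R_j$, and the later positions with copies of $R_1$. Lemma~\ref{scales} gives
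\[
H_1(e^t\nu(w))\geq t\sum_j\ell_j(b_j-\varepsilon)-o(t).
\]
Entropy is at most the logarithm of the number of cubes met, so $d_{\underline B}(X)\geq B(C_q)$.

For the upper bound it suffices to show that $H(Z_1,\dots,Z_s)\leq tB(C_q)+o(t)$, uniformly over random $w\in K_q$. Indeed, for each $t$ we may choose $w$ so that $\fl{e^t\nu(w)}$ is uniform on its possible values. Take the $n_j$ divisible by $\kappa$, and put $P=w(0,n_s]$. Lemmas~\ref{basic}(ii) and~\ref{extend} give
\begin{equation}\label{top}
H(Z_s)\leq n_s\psi_s(P)+O(1)\leq n_sb_s+o(t).
\end{equation}
This settles the case $s=1$.

Now let $d=s=2$. The periodic subspaces are $0$, $E_1$, $E_2=V_1$ and $\R^2$. Let $y$ be the upper exponential growth rate of the number of classes of $\nu(C_q\cap\Sigma^n)$ modulo $E_2$. Then $b_1=\min\{y,\chi_1\}$. If $y\geq\chi_1$, we combine \eqref{top} with the bound $H(Z_1\mid Z_2)\leq(n_1-n_2)\chi_1+O(1)$, which holds because $M$ acts on $\R^2/E_2$ by $\pm e^{\chi_1}$.

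Suppose $y<\chi_1$. A subword of a cycle word can be completed to a cycle word by at most $|Q|$ letters on each side. Hence such subwords of length $n$ have at most $e^{ny+o(n)}$ values modulo $E_2$. Put $T=\nu(P)+E_2$. The vector $Z_1$ is determined by $T$ and $\nu(w(n_2,n_1])+E_2$, so
\[
H(Z_1,Z_2)\leq H(Z_2,T)+(n_1-n_2)y+o(t).
\]
Both $Z_2$ and $T$ are functions of $\nu(P)$, and $H(Z_2\mid T)\leq n_2\chi_2+O(1)$. Therefore
\[
H(Z_2,T)\leq\min\{H(P;0),\ H(P;E_2)+n_2\chi_2\}+O(1).
\]
For large $t$ we have $H(P;E_2)\leq n_2\chi_1$. Since $H(P;0)\leq H(P;E_1)+H(P;E_2)$, it follows that
\[
H(P;0)\leq H(P;E_1)+n_2\chi_1,\qquad H(P;E_2)+n_2\chi_2\leq n_2\chi(\R^2).
\]
So the subspaces $E_1$ and $\R^2$ can be omitted from the definition of $\psi_2(P)$, and the minimum above equals $n_2\psi_2(P)\leq n_2b_2+o(t)$. We conclude that
\[
H(Z_1,Z_2)\leq n_2b_2+(n_1-n_2)b_1+o(t)=tB(C_q)+o(t).\qedhere
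\]
\end{proof}

\subsection{When the dimension does not exist}

The following example adapts Banaji's use of a Liouville digit \cite{Ba26}, with a second state in place of his third coordinate. The effect of overlaps on the box-counting dimension of sets of this shape was observed in \cite{BFM19}.

\begin{proof}[Proof of Theorem D(ii)]
Let $\theta=\sum_{j\geq1}2^{-j!}$. The start state has loops labelled $(a+b\theta,0)$ for $a,b\in\{0,1\}$. The letters $(0,0)$ and $(0,1)$ label edges from it to the second state, and also loops at the second state, which is the only accept state. Then
\[
X=\bigcup_{m\geq0}S_m\times[0,2^{-m}],\qquad S_m=\{2^{-m}(a+b\theta):a,b\in\Z,\ 0\leq a,b<2^m\}.
\]
Let $n=j!$ with $j$ large, and let $r=2^{-(j+1)n}$. Then $\theta=c/2^n+O(r)$ for an odd integer $c$.

The $4^n$ integers $2^na+cb$ with $0\leq a,b<2^n$ are distinct. So $S_n$ has $4^n$ points at mutual distances at least $4^{-n}/2$, and $X$ has at least $8^n$ points with the same separation. Thus $d_{\overline B}(X)\geq3/2$.

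On the other hand, $S_m$ lies within $O(r)$ of a set of $O(2^{m+n})$ multiples of $2^{-m-n}$. If $2^{-m}\geq r$, then $S_m\times[0,2^{-m}]$ is therefore covered by $O(2^n/r)$ squares of side $r$. The rest of $X$ lies in $[0,2]\times[0,r]$. So $X$ is covered by $O(2^nr^{-1}\log(1/r))$ such squares. Since $2^n=r^{-1/(j+1)}$, letting $j\to\infty$ gives $d_{\underline B}(X)\leq1$.
\end{proof}

\end{document}
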